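\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}[1]{\left\lVert#1\right\rVert_{\circ}}
\newcommand{\rms}[1]{\left\lVert#1\right\rVert_{\circ,2}}
\newcommand{\Est}{\textsf{Estimate}}

\title{Sample complexity of multistage stochastic programming:\\ common random numbers meet secret sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} Sample average approximation solves a stochastic program with $T$ random stages and $d$ variables per stage to accuracy $\eps$ with about $(d/\eps^2)^T$ scenarios. Shapiro and Nemirovski (2005) argued from this bound that multistage programs are intractable. We show that the number of conditional samples needed by the best algorithm is $d^T/\eps^2$, up to a polylogarithmic factor per stage. The upper bound evaluates all decisions on common random numbers and writes each cost-to-go function as a chain of paired increments, each estimated uniformly over the decisions. The lower bound hides the optimal decision in a tree of secret shares, and holds for all adaptive randomized algorithms. It has two further consequences. For convex programs in Euclidean spaces of unrestricted dimension, order $\eps^{-2T}$ samples are necessary. For linear programs with $\mathcal O(T^2)$ variables per stage, costs in $[0,1]$ and relatively complete recourse, order $2^T$ samples are necessary even at constant accuracy.

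\medskip\noindent{\bf Keywords} multistage stochastic programming; sample complexity; common random numbers; chaining; multilevel Monte Carlo; lower bounds

\medskip\noindent{\bf Mathematics Subject Classification} 90C15 $\cdot$ 90C60 $\cdot$ 65C05

\section{Introduction}
A multistage stochastic program with $T\ge1$ random stages is a problem
\begin{equation}\label{eq:prob}
\min_{x\in\X_0} f(x),\qquad f(x):=c_0(x)+V_0(x),
\end{equation}
whose cost-to-go functions are given by $V_T\equiv0$ and, for $t=T,\dots,1$,
\begin{equation}\label{eq:dp}
Q_t(x;h_t):=\inf_{y\in\X_t}\bigl\{c_t(x,y;\xi_t)+V_t(y;h_t)\bigr\},\qquad
V_{t-1}(x;h_{t-1}):=\E\bigl[Q_t(x;h_{t-1},\Xi_t)\mid h_{t-1}\bigr].
\end{equation}
Here $\X_t\subset\R^d$, and $h_t=(\xi_1,\dots,\xi_t)$ is the history of a data process $\Xi_1,\dots,\Xi_T$ that the decisions do not influence. The costs $c_t$ may take the value $+\infty$, which expresses constraints. The case $T=1$ is two-stage programming. The law of the data is arbitrary and is accessible only through a simulator that extends a given history by one stage. We ask how many calls to the simulator are needed to find an $\eps$-optimal first-stage decision.

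\paragraph{Contributions and positioning.}
For fixed $T$, conditional sample average approximation (SAA) succeeds with $\tilde{\mathcal O}((d/\eps^2)^T)$ scenarios~\cite{Shapiro06,SN05}. For convex programs, dynamic stochastic approximation~\cite{LanZhou} needs $\mathcal O(\eps^{-2T})$, with no explicit dependence on~$d$. Swamy and Shmoys~\cite{SwamyShmoys} treat a class of linear programs with a number of samples that is polynomial for each fixed~$T$. Shapiro and Nemirovski~\cite{SN05} argued from the SAA bound that multistage programs, even linear ones, are generically intractable at moderate accuracy. That bound concerns one method, and so does the lower bound of Reaiche~\cite{Reaiche}. To our knowledge it has remained open whether another algorithm can avoid the power $\eps^{-2T}$, or the exponential growth in~$T$.

We answer both questions. Let $N(d,T,\eps)$ be the least number of simulator calls that suffices for all programs of unit diameter and unit Lipschitz scale (Definition~\ref{def:N}). Our main result is that, for absolute constants $c,C>0$,
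\begin{equation}\label{eq:main}
\frac1{\eps^2}\Bigl(\frac{c\,d}{\log 2T}\Bigr)^{T}\ \le\ N(d,T,\eps)\ \le\ \frac1{\eps^2}\Bigl(C\,d\,\log^3\frac{2T}{\eps}\Bigr)^{T}
\end{equation}
whenever $\eps\le1/64$ and $d\ge C\log 2T$ (Theorems~\ref{thm:upper} and~\ref{thm:lower}). Each additional stage therefore costs a factor of about $d$, rather than $d/\eps^2$. For fixed $T$ the answer is $\tilde\Theta(d^T\eps^{-2})$, and it remains so for convex programs. If the normalization is Euclidean and $d$ is unrestricted, convex programs require order $\eps^{-2T}$ calls, which is the exponent attained in~\cite{LanZhou}. Finally, linear programs of size polynomial in $T$ require exponentially many calls at constant accuracy (Theorem~\ref{thm:lp}). This proves the thesis of~\cite{SN05} in the simulator model.

The upper bound builds on an idea of Dzahini, Shashaani and Cartis~\cite{DSC}. They evaluate a trust-region step on the samples that selected it. To justify this, they impose a moment condition only on paired increments under common random numbers, and they obtain accuracy uniformly over the region by telescoping across dyadic scales. In~\eqref{eq:dp} the same selection effect occurs at every node of a scenario tree. We keep their condition on increments and their requirement of uniformity. The difference is that their chain runs through points of the region and uses one sample size, whereas ours runs through subtrees of increasing accuracy and gives each link its own sample size.

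Level-dependent sample sizes are the principle of multilevel Monte Carlo~\cite{Giles,Heinrich}. It has been applied recursively to optimal stopping~\cite{MUSE}, to nested expectations and their optimization~\cite{SHK,SyedWang}, and to Bellman equations with finitely many actions~\cite{BJKK}. The branching factor in~\cite{BJKK} is polynomial in the number of actions, which would be about $\eps^{-d}$ after discretizing~\eqref{eq:dp}. Here only the logarithm of that number enters.

Earlier hardness results do not give the lower bounds. The exponential bound for planning in~\cite{KMN} and the PSPACE-hardness in~\cite{DyerStougie} rely on transitions that depend on the decisions. The \#P-hardness in~\cite{HKW} requires very high accuracy. For optimal stopping, a special case of~\eqref{eq:prob}, polynomially many samples in $T$ do suffice at fixed accuracy~\cite{ChenGoldberg}. The difficulty is that one scenario reveals the costs of all decisions at once, and that a small fraction of the scenarios has little effect on the objective. The optimal decision must thus affect most scenarios and yet be invisible in any small set of them. We achieve this by composing a secret sharing scheme~\cite{CCGHV,Shamir} with itself, and by letting the decision maker act as the prover in a sum-check protocol~\cite{LFKN}. The view of stochastic optimization as a game against nature is due to~\cite{Papa}, and a similar tree of secrets appears in recursive Fourier sampling~\cite{BV}.

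\subsubsection*{Notation}
We write $[n]:=\{1,\dots,n\}$ and use natural logarithms unless a base is shown. For a prime $q$, $\F_q$ is the field with $q$ elements and $\langle\cdot,\cdot\rangle$ is the standard bilinear form on $\F_q^b$. Mutual information is denoted by $I$ and binary entropy by $H$.

\section{General framework for the uniform accuracy of chained estimators}\label{sec:frame}
The results of this section do not involve optimization. They concern real functions on a set $\Net$ with at most $M$ elements, where $M\ge8$. A \emph{paired increment} of a function $g$ is a difference $g(x)-g(y)$. For a function $g$ and a random function $G$, put
\[
\osc{g}:=\max_{x,y\in\Net}\bigl(g(x)-g(y)\bigr),\qquad \rms{G}:=\bigl(\E\osc{G}^2\bigr)^{1/2},\qquad \kappa:=48\log M .
\]
These seminorms ignore additive constants. If $\rms G<\infty$, the mean $\E G$ is defined up to a constant through its paired increments, which is all we need.

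The first lemma is a form of Nemirovski's inequality~\cite{DGVW}, and the second follows from Bernstein's inequality.

\begin{lemma}\label{lem:type}
If $Y_1,\dots,Y_n$ are independent and $\rms{Y_i}<\infty$ for all $i$, then
\[
\rms{\textstyle\sum_i(Y_i-\E Y_i)}^2\le\kappa\sum_i\rms{Y_i}^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:bern}
Suppose that every paired increment $D$ of a random function $Y$ satisfies
\begin{equation}\label{eq:mom}
\E|D|^s\le\frac{s!}{2}\,2^s\qquad\text{for all integers }s\ge2 .
\end{equation}
If $\bar Y$ is the average of $n\ge\kappa$ independent copies of $Y$, then $\rms{\bar Y-\E Y}^2\le\kappa/n$.
\end{lemma}

The proofs are in Appendix~\ref{app:A}. We now combine the two lemmas along a chain whose links shrink geometrically. For $\alpha\in(0,1]$ and integers $j,k\ge0$, define
\begin{equation}\label{eq:nk}
\delta_j:=2^{1-j},\qquad n_k:=\bigl\lceil72\,\kappa\,\alpha^{-1}2^{(2+\alpha)k}\bigr\rceil .
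\end{equation}
Since $2^{-\alpha}\le1-\alpha/2$, we have
\begin{equation}\label{eq:geo}
\sum_{k\ge0}2^{-\alpha k}\le 2/\alpha .
\end{equation}

\begin{theorem}[chained estimator]\label{thm:chain}
Let $G_0,\dots,G_{\ell+1}$ be random functions on one probability space. Assume that the paired increments of $G_0$ satisfy~\eqref{eq:mom}, and that $\rms{G_j-G_{j-1}}\le3\delta_j$ for $j\in[\ell+1]$. Put $Y_0:=G_0$ and $Y_j:=G_j-G_{j-1}$. Let $\bar Y_j$ be the average of $n_{\ell+1-j}$ copies of $Y_j$, all copies being independent. Then
\[
\rms{\textstyle\sum_{j=0}^{\ell+1}\bar Y_j-\E G_{\ell+1}}\le\delta_{\ell+1}.
\]
\end{theorem}
\begin{proof}
The means telescope, so $\sum_j\E Y_j=\E G_{\ell+1}$. Lemma~\ref{lem:bern} gives
\[
\rms{\bar Y_0-\E Y_0}^2\le\kappa/n_{\ell+1}\le4^{-(\ell+1)}=\delta_{\ell+1}^2/4 .
\]
For $j\ge1$ write $k=\ell+1-j$, so that $\delta_j=2^k\delta_{\ell+1}$. Apply Lemma~\ref{lem:type} to all the copies with $j\ge1$, each divided by its sample size. With~\eqref{eq:nk} and~\eqref{eq:geo}, this gives
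\[
\rms{\textstyle\sum_{j\ge1}(\bar Y_j-\E Y_j)}^2\le\kappa\sum_{k=0}^{\ell}\frac{9\cdot4^k\delta_{\ell+1}^2}{n_k}\le\frac{\alpha\,\delta_{\ell+1}^2}{8}\sum_{k\ge0}2^{-\alpha k}\le\frac{\delta_{\ell+1}^2}{4}.
\]
The triangle inequality yields the claim.
\end{proof}

The most accurate link is sampled only $n_0=\mathcal O(\alpha^{-1}\log M)$ times, however large $\ell$ is. This number will take the place of the branching factor $d/\eps^2$ of SAA.

\section{Algorithmic framework and resulting scenario tree}\label{sec:alg}
Section~\ref{sec:model} fixes the problem class and the sampling model. Section~\ref{sec:method} describes the method.

\subsection{Problem class and sampling model}\label{sec:model}
The data take values in Polish spaces, and the sets, costs and transition kernels are Borel. The infima below are then universally measurable~\cite{BS}. As in~\cite{DSC}, the quantitative condition is placed on paired increments, so the noise in the costs themselves need only be integrable.

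\begin{assumption}\label{ass:main}
Each $\X_t\subset\R^d$ is nonempty and has diameter at most $1$ for some norm $\|\cdot\|_{(t)}$. The functions $Q_t$ and $V_t$ and the value $\inf f$ are finite. For every $t\in[T]$, every history $h$ of length $t-1$, all $x,y\in\X_{t-1}$ and all integers $s\ge2$,
\begin{equation}\label{eq:ass}
\E\bigl[\,|Q_t(x;h,\Xi_t)-Q_t(y;h,\Xi_t)|^s\mid h\bigr]\le\frac{s!}{2}\,\|x-y\|_{(t-1)}^s .
\end{equation}
\end{assumption}

Condition~\eqref{eq:ass} holds if each $Q_t(\cdot;h_t)$ is $1$-Lipschitz. Its case $s=2$ shows that each $V_t(\cdot;h_t)$ is $1$-Lipschitz, and hence varies by at most $1$ over $\X_t$. A diameter $D$ and a Lipschitz scale $L$ are covered by replacing $\eps$ with $\eps/(LD)$.

\begin{definition}\label{def:N}
An algorithm is given the sets, norms and cost functions, but not the law of the data. In one \emph{draw} it submits a history $h$ of length $t<T$ and receives a fresh sample of $\Xi_{t+1}$ given~$h$. It may be adaptive and randomized, and its other computations are free. It is \emph{$\eps$-correct} on a class of programs if, for every program in the class, its output $\hat X\in\X_0$ satisfies $f(\hat X)\le\inf f+\eps$ with probability at least $3/4$. The \emph{sample complexity} of the class is the least worst-case number of draws of an $\eps$-correct algorithm. For the class of all programs satisfying Assumption~\ref{ass:main} it is denoted by $N(d,T,\eps)$.
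\end{definition}

\subsection{The chained scenario tree method}\label{sec:method}
Fix $\eps\in(0,1]$ and set
\begin{equation}\label{eq:param}
r:=\frac{\eps}{8T},\qquad M:=\Bigl(1+\frac2r\Bigr)^d,\qquad \alpha:=\frac{T}{T+\log(32/\eps)},\qquad \ell_\star:=\Bigl\lceil\log_2\frac{16}{\eps}\Bigr\rceil .
\end{equation}
Let $\Net_t$ be a maximal subset of $\X_t$ with pairwise distances greater than $r$. Comparing volumes gives $|\Net_t|\le M$. By maximality, a nearest-point map $\pi_t:\X_t\to\Net_t$ moves each point by at most $r$. For $g:\Net_t\to\R$, define
\[
(\B_t^{\xi}g)(x):=\inf_{y\in\X_t}\bigl\{c_t(x,y;\xi)+g(\pi_ty)\bigr\},\qquad x\in\Net_{t-1}.
\]
This is finite, because it differs from $Q_t$ by a bounded amount.

The following routine estimates $V_t(\cdot;h)$ on $\Net_t$, up to an additive constant. Each sampled successor is shared by all decisions and by both ends of a link.

\begin{center}
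\fbox{\begin{minipage}{0.94\linewidth}
\textbf{Algorithm 1:} $\Est(t,h,\ell)$, for a history $h$ of length $t$ and a level $\ell\ge0$

\smallskip
\textbf{[0] Base case}\\
\hspace*{5mm}If $t=T$ or $\ell=0$, return the zero function on $\Net_t$.

\textbf{[1] Sampling}\\
\hspace*{5mm}For each $j=0,\dots,\ell+1$, draw a batch of $n_{\ell+1-j}$ samples of $\Xi_{t+1}$ given $h$.

\textbf{[2] Links}\\
\hspace*{5mm}For each sample $\xi$ of batch $0$, set $Y=\B_{t+1}^{\xi}0$.\\
\hspace*{5mm}For each sample $\xi$ of batch $j\ge1$, make two new recursive calls and set
\[
Y=\B_{t+1}^{\xi}\,\Est\bigl(t+1,(h,\xi),j\bigr)-\B_{t+1}^{\xi}\,\Est\bigl(t+1,(h,\xi),j-1\bigr).
\]
\textbf{[3] Aggregation}\\
\hspace*{5mm}Average $Y$ within each batch and return the sum of the averages.
\end{minipage}}
\end{center}

The method computes $\hat V:=\Est(0,\emptyset,\ell_\star)$. It outputs a point $\hat X$ that minimizes $c_0(x)+\hat V(\pi_0x)$ over $\X_0$ to within $\eps/4$. Its draws form an unbalanced scenario tree whose shape depends only on $d$, $T$ and~$\eps$.

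\paragraph{Roadmap of the analysis.}
\begin{enumerate}
\item Section~\ref{sec:acc} shows that a call at level $\ell$ has error at most $\delta_\ell$, uniformly over the decisions.
\item Section~\ref{sec:hard} constructs programs in which a node reveals nothing until many of its children have been explored in depth.
\item Section~\ref{sec:compl} counts the draws of the method and specializes the construction to each problem class.
\end{enumerate}

\section{Discretization and uniform accuracy}\label{sec:acc}
Algorithm~1 targets the solution of~\eqref{eq:dp} on the nets, defined by
\[
\tilde V_T:=0,\qquad \tilde V_{t-1}(\cdot;h):=\E\bigl[\B_t^{\Xi_t}\tilde V_t(\cdot;h,\Xi_t)\mid h\bigr].
\]
The next lemma shows that minimization does not amplify a uniform error, however the minimizer depends on the samples. It also bounds the effect of the nets.

\begin{lemma}\label{lem:net}
Let Assumption~\ref{ass:main} hold.
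\begin{enumerate}
\item[\textup{(a)}] For all $g,g':\Net_t\to\R$, $\osc{\B_t^\xi g-\B_t^\xi g'}\le\osc{g-g'}$.
\item[\textup{(b)}] For all $t$, $h$ and $y\in\X_t$, $|\tilde V_t(\pi_ty;h)-V_t(y;h)|\le(T-t+1)r\le\eps/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
If two functions differ pointwise by an amount in an interval, then so do their infima. Hence every value of $\B_t^\xi g-\B_t^\xi g'$ lies between $\min(g-g')$ and $\max(g-g')$, which is~(a).

Part~(b) is trivial for $t=T$. If it holds for $t$, the same observation gives $|\B_t^{\xi_t}\tilde V_t-Q_t|\le(T-t+1)r$ on $\Net_{t-1}$. Taking conditional expectations gives the same bound for $|\tilde V_{t-1}-V_{t-1}|$ on $\Net_{t-1}$. Replacing $V_{t-1}(\pi_{t-1}y)$ by $V_{t-1}(y)$ adds at most~$r$. Finally, $(T+1)r\le\eps/4$ by~\eqref{eq:param}.
\end{proof}

\begin{theorem}[uniform accuracy]\label{thm:acc}
Let Assumption~\ref{ass:main} hold. For every $t$, every history $h$ of length $t$ and every $\ell\ge0$,
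\[
\rms{\Est(t,h,\ell)-\tilde V_t(\cdot;h)}\le\delta_\ell .
\]
\end{theorem}
\begin{proof}
We use backward induction on $t$, the case $t=T$ being trivial. For $\ell=0$, Lemma~\ref{lem:net}(b) gives $\|\tilde V_t\|_\circ\le1+\eps/2\le\delta_0$.

Let $t<T$ and $\ell\ge1$. Draw $\Xi$ from the law of $\Xi_{t+1}$ given $h$, and write $\B:=\B_{t+1}^{\Xi}$ and $W:=\tilde V_{t+1}(\cdot;h,\Xi)$. Given $\Xi$, let $U_j$ be the output of $\Est(t+1,(h,\Xi),j)$, independently for $j=0,\dots,\ell+1$. Put $G_j:=\B U_j$. The output of Algorithm~1 has the law of the estimator of Theorem~\ref{thm:chain} for this chain, and we check the two hypotheses of that theorem.

The induction hypothesis, applied conditionally on $\Xi$, gives $\rms{U_j-W}\le\delta_j$. By Lemma~\ref{lem:net}(a),
\[
\rms{G_j-G_{j-1}}\le\delta_j+\delta_{j-1}=3\delta_j .
\]
Next, $G_0(x)=\inf_yc_{t+1}(x,y;\Xi)$. All values of $Q_{t+1}-G_0$ therefore lie between $\inf V_{t+1}$ and $\sup V_{t+1}$, an interval of length at most~$1$. Thus a paired increment of $G_0$ differs by at most $1$ from the corresponding increment of $Q_{t+1}$. By~\eqref{eq:ass} its $L^s$ norm is at most $(s!/2)^{1/s}+1\le2(s!/2)^{1/s}$, which is~\eqref{eq:mom}.

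Theorem~\ref{thm:chain} shows that the output is within $\delta_{\ell+1}$ of $\E G_{\ell+1}$. By Jensen's inequality and Lemma~\ref{lem:net}(a),
\[
\osc{\E G_{\ell+1}-\tilde V_t(\cdot;h)}\le\E\osc{\B U_{\ell+1}-\B W}\le\delta_{\ell+1}.
\]
The two errors add up to $\delta_\ell$.
\end{proof}

\section{Construction of the hard instances}\label{sec:hard}
Every node of the scenario tree will carry a hidden label, and only the labels of leaves are ever observed. The decision maker states a claim about the current label and must pass consistent claims to the children. Two properties are needed. A false claim should remain false at most children, and the labels of a few children should carry no information about their parent.

\subsection{Sharing schemes}
\begin{definition}\label{def:scheme}
Vectors $\gamma_1,\dots,\gamma_\nu\in\F_q^b$, with $\nu\ge m$, form an \emph{$m$-private scheme} if any $m$ of them are linearly independent and
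\begin{equation}\label{eq:theta}
\theta:=\max_{a\in\F_q^b}\ \frac1\nu\,\bigl|\{i\in[\nu]:1+\langle a,\gamma_i\rangle=0\}\bigr|\ \le\ \frac1{2T}.
\end{equation}
\end{definition}

The first scheme below is a random linear code, as in~\cite{CCGHV}, and its field does not grow with~$m$. The second is Shamir's scheme~\cite{Shamir}.

\begin{lemma}\label{lem:scheme}
For all $m,T\ge1$ there are $m$-private schemes with
\begin{enumerate}
\item[\textup{(a)}] $q\le100T^2$, $b=3m$ and $\nu=18Tm$;
\item[\textup{(b)}] $q\le4Tm$, $b=m$ and $\nu=q-1$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app:B}.

\subsection{The program and its cost-to-go functions}\label{sec:program}
Fix an $m$-private scheme, integers $d_0,J\ge1$ and $\beta\in(0,1]$. Consider a tree of depth $T$ whose root has the children $(i,j)\in[d_0]\times[J]$. Every node $u$ of depth $1\le t<T$ has the children $(u,i)$, $i\in[\nu]$.

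\paragraph{Labels.} Draw $Z$ uniformly from $\{0,1\}^{d_0}$. Independently for each node $(i,j)$ of depth one, let its label $v(i,j)\in\{0,1\}\subseteq\F_q$ equal $Z_i$ with probability $(1+\beta)/2$. For each node $u$ of depth $1\le t<T$, draw $a_u$ uniformly and independently from $\F_q^b$, and set
\[
v(u,i):=v(u)+\langle a_u,\gamma_i\rangle,\qquad i\in[\nu].
\]
The labels are drawn once, and each outcome defines one program.

\paragraph{Data.} The data process walks from the root to a leaf, choosing each child uniformly. The datum $\xi_t$ is the index of the chosen child, and $\xi_T$ also contains the label of the leaf. A draw thus reveals at most one leaf label.

\paragraph{Decisions.} A \emph{claim} is a probability vector on $\F_q$.
\begin{itemize}
\item The first-stage decision is $x\in[0,1]^{d_0}$. It passes to the child $(i,j)$ the claim with mass $x_i$ at $1$ and mass $1-x_i$ at $0$.
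\item At a node of depth $1\le t<T$ with incoming claim $p$, the decision is a distribution $\mu$ of pairs $(s,a)\in\F_q\times\F_q^b$ under which $s$ has law $p$. It passes to child $i$ the law of $s+\langle a,\gamma_i\rangle$ under~$\mu$.
\item At a leaf $u$ with incoming claim $p$, the cost $1-p(v(u))$ is paid. There are no other costs, and $\X_T=\{0\}$.
\end{itemize}
The sets and cost functions are the same for all outcomes of the labels. Only the law of $\Xi_T$ varies. In the \emph{pure version}, $x$ is restricted to $\{0,1\}^{d_0}$ and each $\mu$ to point masses.

\begin{lemma}\label{lem:ctg}
In both versions, the optimal cost-to-go at a node $u$ of depth $t\ge1$ with incoming claim $p$ is
\[
\psi_t\bigl(1-p(v(u))\bigr),\qquad\text{where }\ \psi_t:=(1-\theta)^{T-t}\in[1/2,1].
\]
\end{lemma}
\begin{proof}
The formula holds for $t=T$. Assume that it holds at depth $t+1$. The expected cost of a decision $\mu$ at $u$ is then $\psi_{t+1}\sum_{s,a}\mu(s,a)\,\rho(s,a)$, where
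\[
\rho(s,a):=\frac1\nu\,\bigl|\{i\in[\nu]:\ s-v(u)+\langle a-a_u,\gamma_i\rangle\ne0\}\bigr| .
\]
If $s=v(u)$, then $\rho(s,a_u)=0$. If $s\ne v(u)$, dividing by $s-v(u)$ and using~\eqref{eq:theta} gives $\min_a\rho(s,a)=1-\theta$. An optimal $\mu$ attaches a minimizing $a$ to each $s$, and it is a point mass when $p$ is. Its cost is $\psi_{t+1}(1-\theta)(1-p(v(u)))$. Finally, $\psi_t\ge1-T\theta\ge1/2$.
\end{proof}

Let $\bar v_i:=J^{-1}\sum_jv(i,j)$. Lemma~\ref{lem:ctg} gives $f(x)=\psi_1d_0^{-1}\sum_i\bigl(\bar v_i+x_i(1-2\bar v_i)\bigr)$, and hence
\begin{equation}\label{eq:gap}
f(x)-f(Z)=\frac{\psi_1}{d_0}\sum_{i=1}^{d_0}(2Z_i-1)(2\bar v_i-1)\,|x_i-Z_i| .
\end{equation}

\subsection{Information carried by the draws}
By Lemma~\ref{lem:ctg}, a label affects the objective at every depth with almost no attenuation. The next lemma shows that it nevertheless takes exponentially many leaves to detect.

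\begin{lemma}\label{lem:secret}
Let $u$ have depth $t\ge1$, and let $S$ be a fixed set of fewer than $(m+1)^{T-t}$ leaves of the subtree rooted at~$u$. The joint law of the labels of $S$, given $v(u)$, does not depend on $v(u)$.
\end{lemma}
\begin{proof}
For $t=T$ the set $S$ is empty. Let $t<T$, and call a child of $u$ \emph{heavy} if its subtree contains at least $(m+1)^{T-t-1}$ elements of $S$. There are at most $m$ heavy children. Given the labels of all the children, their subtrees are independent. By induction, the labels of $S$ below any other child have a law that does not depend on that child's label. The conditional law of the labels of $S$ therefore depends only on the labels of the heavy children. The corresponding vectors $\gamma_i$ are linearly independent and $a_u$ is uniform, so these labels are jointly uniform for every value of $v(u)$.
\end{proof}

We combine this with the usual information argument for the two-stage case (see~\cite{ABRW}).

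\begin{theorem}\label{thm:info}
Let $\eps\le1/64$, $\beta:=64\eps$, and let $J$ be sufficiently large. In either version, an algorithm that is $\eps$-correct on the programs of Section~\ref{sec:program} makes, in the worst case, at least
\[
2^{-18}\,d_0\,(m+1)^{T-1}\,\eps^{-2}
\]
draws.
\end{theorem}
\begin{proof}
Suppose that the algorithm makes at most $N$ draws, and put $K:=(m+1)^{T-1}$. Probabilities are taken over the labels as well as the run.

\emph{Step 1 (The output determines most of $Z$).}
By the law of large numbers, we may choose $J$ so that, with probability at least $0.95$, $(2Z_i-1)(2\bar v_i-1)\ge\beta/2$ for all~$i$. With probability at least $0.7$ this event holds and $\hat X$ is $\eps$-optimal. In that case~\eqref{eq:gap} gives
\[
\|\hat X-Z\|_1\le4d_0\eps/\beta=d_0/16,
\]
so the coordinatewise rounding $\hat Z$ of $\hat X$ differs from $Z$ in at most $d_0/8$ places. The average of the numbers $e_i:=\pr(\hat Z_i\ne Z_i)$ is therefore at most $0.3+0.7/8<0.4$. The $Z_i$ are independent, so the inequalities of Fano, Pinsker and Jensen give
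\begin{equation}\label{eq:Ilow}
I(Z;\hat Z)\ge\sum_i\bigl(\log2-H(e_i)\bigr)\ge2\sum_i\bigl(\tfrac12-e_i\bigr)^2\ge\frac{d_0}{50}.
\end{equation}

\emph{Step 2 (Few labels of depth one are consulted).}
Given $Z$ and the labels of depth one, the subtrees rooted at depth one are independent, and the law of each depends only on the label of its root. We may therefore generate leaf labels on demand. When a draw reaches a new leaf in the subtree of a node $u$ of depth one, we sample its label conditionally on $v(u)$ and on the leaf labels already generated in that subtree. Each leaf is chosen from earlier answers and independent randomness, so this reproduces the law of the run.

As long as fewer than $K$ leaves of that subtree have been reached, counting the new one, Lemma~\ref{lem:secret} shows that this conditional law does not depend on $v(u)$. Hence $v(u)$ need not be consulted until the $K$th distinct leaf is reached. At most $N/K$ labels of depth one are consulted in total. The output is a function of these labels and of randomness that is independent of $Z$ and of all labels of depth one.

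\emph{Step 3 (Each consulted label carries little information).}
Given $Z$, this randomness and the labels consulted earlier, a newly consulted label $v(i,j)$ equals $Z_i$ with probability $(1+\beta)/2$. Its conditional mutual information with $Z$ is thus at most $\log2-H((1+\beta)/2)\le\beta^2$. The chain rule gives $I(Z;\hat Z)\le\beta^2N/K$. With~\eqref{eq:Ilow}, we obtain $N\ge d_0K/(50\cdot64^2\eps^2)$, and $50\cdot64^2\le2^{18}$.
\end{proof}

\section{Complexity analysis}\label{sec:compl}
The upper bound follows from Theorem~\ref{thm:acc} and a count of the draws. The lower bounds follow from Theorem~\ref{thm:info} once the decisions $\mu$ are written as vectors of $\R^d$. They differ only in this encoding and in the choice of scheme.

\subsection{Upper bound}
\begin{theorem}\label{thm:upper}
For all $d,T\ge1$ and $\eps\in(0,1]$, the method of Section~\ref{sec:method} is $\eps$-correct under Assumption~\ref{ass:main}. For an absolute constant $C$, it makes at most
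\[
\frac1{\eps^2}\left[C\,d\,\log\Bigl(\frac{2T}{\eps}\Bigr)\Bigl(1+\frac{\log(1/\eps)}{T}\Bigr)^2\right]^T
\]
draws.
\end{theorem}
\begin{proof}
Compare $\hat X$ with any feasible $x$, and apply Lemma~\ref{lem:net}(b) at both points. This gives
\[
f(\hat X)-f(x)\le\frac\eps4+2\cdot\frac\eps4+\|\hat V-\tilde V_0\|_\circ .
\]
Since $\delta_{\ell_\star}\le\eps/8$, Theorem~\ref{thm:acc} and Markov's inequality show that the last term exceeds $\eps/4$ with probability at most $1/4$. The method is therefore $\eps$-correct.

Let $S_t(\ell)$ be the number of draws made by $\Est(t,h,\ell)$. Put $\omega:=2+2\alpha$ and $A:=7008\,\kappa\,\alpha^{-2}$. We show by backward induction that
\begin{equation}\label{eq:cost}
S_t(\ell)\le A^{T-t}\,2^{\omega\ell}.
\end{equation}
This is clear for $t=T$ and for $\ell=0$. Otherwise, a sample of batch $j$ costs one draw and at most two recursive calls at levels at most $j$. It thus costs at most $3A^{T-t-1}2^{\omega j}$ draws. Using $n_k\le73\kappa\alpha^{-1}2^{(2+\alpha)k}$, $2^\omega\le16$ and~\eqref{eq:geo}, we find
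\[
S_t(\ell)\le\frac{219\,\kappa}{\alpha}\,A^{T-t-1}\,2^{\omega(\ell+1)}\sum_{k\ge0}2^{-\alpha k}\le\frac{7008\,\kappa}{\alpha^2}\,A^{T-t-1}\,2^{\omega\ell},
\]
which is~\eqref{eq:cost}.

By~\eqref{eq:param}, $2^{\ell_\star}\le32/\eps$ and $(32/\eps)^{2\alpha}\le e^{2T}$. The total number of draws is hence at most $(32/\eps)^2(e^2A)^T$. It remains to substitute $\kappa=48\,d\log(1+16T/\eps)$ and $\alpha^{-1}=1+\log(32/\eps)/T$.
\end{proof}

\subsection{Lower bounds}
Call a program \emph{polyhedral} if its sets $\X_t$ are polytopes and its costs and linking constraints are affine in the decisions. Such programs are convex. Let $N_\infty(d,T,\eps)$ be the sample complexity of polyhedral programs whose sets have diameter at most $1$ and whose functions $Q_t$ are $1$-Lipschitz, both for the maximum norm. Define $N_2(d,T,\eps)$ likewise for the Euclidean norm. We keep the finiteness conditions of Assumption~\ref{ass:main}, so both quantities are at most $N(d,T,\eps)$.

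\begin{theorem}\label{thm:lower}
Let $T\ge1$ and $\eps\le1/64$. Put $w:=\lceil\log_2(100T^2)\rceil$ and $d':=\min\{d,\lfloor(64\eps)^{-2}\rfloor\}$.
\begin{enumerate}
\item[\textup{(a)}] If $d\ge4w$, then $\displaystyle N(d,T,\eps)\ge\frac{d}{2^{18}\eps^2}\Bigl(\frac d{4w}\Bigr)^{T-1}$.
\item[\textup{(b)}] If $d\ge1900T^3$, then $\displaystyle N_\infty(d,T,\eps)\ge\frac{d}{2^{18}\eps^2}\Bigl(\frac d{1900T^3}\Bigr)^{T-1}$.
\item[\textup{(c)}] If $d'\ge1900T^3$, then $\displaystyle N_2(d,T,\eps)\ge\frac{1}{2^{18}\eps^2}\Bigl(\frac{d'}{1900T^3}\Bigr)^{T-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the scheme of Lemma~\ref{lem:scheme}(a), and pad vectors with zeros where necessary.

(a) Take the pure version with $d_0:=d$ and $m:=\lfloor d/(4w)\rfloor$. A pair $(s,a)$ can be written with $(3m+1)w\le d$ bits, so every $\X_t$ can be taken in $\{0,1\}^d$. For the maximum norm this set has diameter $1$, and every function on it with values in $[0,1]$ is $1$-Lipschitz. Assumption~\ref{ass:main} therefore holds. Apply Theorem~\ref{thm:info} with $m+1\ge d/(4w)$.

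(b) Take the unrestricted version with $d_0:=d$ and $m:=\lfloor d/(1900T^3)\rfloor$. A decision $\mu$ enters the program only through the law of $s$ and the $\nu$ outgoing claims. Represent it by these $\nu+1$ probability vectors, which have $(\nu+1)q\le1900T^3m\le d$ coordinates in total. The resulting set $\X_t$ is a linear image of a simplex, and hence a polytope in $[0,1]^d$.

The linking constraint equates the first block of the decision with the incoming claim. That claim is an affine function of the previous decision, so the constraints and the terminal cost are affine. By Lemma~\ref{lem:ctg}, each $Q_t(\cdot;h_t)$ is an affine function of a single coordinate, with slope at most $1$ in absolute value. The programs thus belong to the class, and Theorem~\ref{thm:info} applies with $m+1\ge d/(1900T^3)$.

(c) Take the programs of~(b) in dimension $d'$, for the accuracy $\eps\sqrt{d'}\le1/64$. Divide all decisions and costs by $\sqrt{d'}$. The sets now have Euclidean diameter at most~$1$. Each $Q_t$ still depends on a single coordinate with slope at most $1$ in absolute value, so it is $1$-Lipschitz for the Euclidean norm. An $\eps$-optimal decision of the scaled program gives an $\eps\sqrt{d'}$-optimal decision of the original one. The bound proved in~(b), at $(d',\eps\sqrt{d'})$, is the claim.
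\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower}(a) give~\eqref{eq:main}. For fixed $T$, part~(b) shows that convex programs already require order $d^T\eps^{-2}$ draws. Part~(c) gives $N_2=\Omega(\eps^{-2T})$ once $d\ge\eps^{-2}$.

The polytopes above may have many facets. The last result concerns linear programs with a short description.

\begin{theorem}[linear programs]\label{thm:lp}
Let $m,T\ge1$ and $\eps\le1/64$. There is a class of multistage linear programs with the following properties.
\begin{itemize}
\item Each stage has at most $(4Tm)^{m+1}$ variables in $[0,1]$ and at most $4Tm$ equality constraints, with coefficients in $\{0,\pm1\}$.
\item The total cost lies in $[0,1]$, recourse is relatively complete, and Assumption~\ref{ass:main} holds.
\item The sample complexity is at least $2^{-18}(m+1)^{T-1}\eps^{-2}$.
\end{itemize}
\end{theorem}
\begin{proof}
Use the scheme of Lemma~\ref{lem:scheme}(b) with $d_0=1$, and take the $q^{m+1}$ probabilities $\mu(s,a)$ as variables. The constraints are $\sum_a\mu(s,a)=p(s)$ for $s\in\F_q$. Each $p(s)$ is a sum of variables of the previous stage, or, at depth one, equals $x$, $1-x$ or $0$. These constraints are feasible for every claim $p$, and they force $\mu$ to lie in the probability simplex, which we take as $\X_t$.

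Give the simplex the norm $\frac12\|\cdot\|_1$, for which it has diameter~$1$. By Lemma~\ref{lem:ctg}, for $t\ge2$ the function $Q_t$ has the form $\psi_t(1-\mu(E))$ for a set $E$ of pairs, so it is $1$-Lipschitz. The function $Q_1$ is $1$-Lipschitz on $[0,1]$. Theorem~\ref{thm:info} gives the bound.
\end{proof}

\begin{remark}[relation to~\cite{SN05}]
With $m=1$ and $\eps=1/64$, linear programs with at most $16T^2$ variables per stage require $2^{T-7}$ draws. Since $m$ is arbitrary, there is no constant $C$ for which $C^T$ times a polynomial in the size of the program suffices. These statements need no complexity-theoretic hypothesis. They do use dependence between stages, because the label of a leaf is a function of the whole history.
\end{remark}

\section{Concluding remarks}
Up to a polylogarithmic factor per stage, the sample complexity of multistage stochastic programming is $d^T/\eps^2$. Both bounds come from counting the children of a node that must be solved accurately. Uniform accuracy of paired increments shows that about $d$ of them are enough, and secret sharing shows that about $d$ can be necessary. The exponential dependence on the number of stages is thus intrinsic, while the power $\eps^{-2T}$ is intrinsic only in high dimension.

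The upper bound counts draws only. The method works on nets whose size is exponential in $d$, and we do not know whether convex programs can be solved with the same number of draws in time polynomial in~$d$. The exact logarithmic factors also remain open, as does the factor $d$ between our two bounds on $N_2$ when $d$ is small compared with $\eps^{-2}$.

\appendix
\section{Proofs for Section~\ref{sec:frame}}\label{app:A}
\begin{proof}[Proof of Lemma~\ref{lem:type}]
Let $\sigma_i$ be independent uniform signs. By symmetrization,
\[
\E\osc{\textstyle\sum_i(Y_i-\E Y_i)}^2\le4\,\E\osc{\textstyle\sum_i\sigma_iY_i}^2 .
\]
Condition on the $Y_i$ and put $\tau^2:=\sum_i\osc{Y_i}^2$, which we may assume positive. For each of the at most $M^2$ pairs $(x,y)$, the sum $R:=\sum_i\sigma_i(Y_i(x)-Y_i(y))$ satisfies $\E e^{\lambda R}\le e^{\lambda^2\tau^2/2}$ for all real~$\lambda$. Take $\lambda=\Gamma/(\sqrt2\,\tau)$ with $\Gamma$ an independent standard Gaussian, and integrate over $\Gamma$. This gives $\E e^{R^2/(4\tau^2)}\le\E e^{\Gamma^2/4}=\sqrt2$. By Jensen's inequality,
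\[
\E\max_{x,y}R^2\le4\tau^2\log(\sqrt2M^2)\le12\,\tau^2\log M .
\]
Taking expectations over the $Y_i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bern}]
We use Bernstein's inequality in the following form~\cite[Theorem~2.10]{BLM}. If $D_1,\dots,D_n$ are independent and $\sum_i\E|D_i|^s\le\frac{s!}2\,v\,c^{s-2}$ for all integers $s\ge2$, then for all $z>0$,
\[
\pr\Bigl(\textstyle\sum_i(D_i-\E D_i)\ge\sqrt{2vz}+cz\Bigr)\le e^{-z}.
\]
By~\eqref{eq:mom}, it applies to each paired increment with $v=4n$ and $c=2$. Put $\varphi(z):=\sqrt{8z/n}+2z/n$. A union bound over ordered pairs gives
\[
\pr\bigl(\|\bar Y-\E Y\|_\circ\ge\varphi(2\log M+z)\bigr)\le e^{-z}\qquad\text{for all }z\ge0 .
\]
Thus $\|\bar Y-\E Y\|_\circ$ is stochastically dominated by $\varphi(S)$, where $S-2\log M$ is a standard exponential variable. Since $\log M\ge2$, we have $\E S\le\frac52\log M$ and $(\E S^2)^{1/2}\le3\log M$. Using $n\ge48\log M$, we conclude that
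\[
\rms{\bar Y-\E Y}\le\sqrt{\frac{20\log M}{n}}+\frac{6\log M}{n}\le(\sqrt{20}+1)\sqrt{\frac{\log M}{n}}\le\sqrt{\frac\kappa n}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:scheme}}\label{app:B}
\begin{proof}
(a) By Bertrand's postulate there is a prime $q$ with $50T^2<q\le100T^2$. Draw $\gamma_1,\dots,\gamma_\nu$ independently and uniformly from $\F_q^{3m}$, where $\nu=18Tm$.

A given set of $m$ of these vectors is linearly dependent with probability at most $q^{m-3m}$. There are at most $(e\nu/m)^m=(18eT)^m\le q^m$ such sets. The independence condition therefore fails with probability at most $q^{-m}$.

For $a=0$, no index satisfies $1+\langle a,\gamma_i\rangle=0$. For a fixed $a\ne0$, each index satisfies it independently with probability $1/q$. At least $9m=\nu/(2T)$ indices do so with probability at most
\[
\binom{\nu}{9m}q^{-9m}\le(2eT/q)^{9m}\le q^{-9m/2}.
\]
A union bound over $a$ shows that~\eqref{eq:theta} fails with probability at most $q^{-3m/2}$. The two failure probabilities sum to less than~$1$, so a scheme exists.

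(b) Take a prime $q$ with $2Tm<q\le4Tm$, and let $\gamma_i:=(i,i^2,\dots,i^m)$ for the $q-1$ nonzero elements $i$ of $\F_q$. Any $m$ of these vectors form a Vandermonde matrix with rows scaled by nonzero elements, so they are linearly independent. For every $a$, the expression $1+\langle a,\gamma_i\rangle$ is a nonzero polynomial in $i$ of degree at most~$m$. Hence $\theta\le m/(q-1)\le1/(2T)$.
\end{proof}

\end{document}
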